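\documentclass[journal]{IEEEtran}
\usepackage{cite,amsmath,amssymb}

\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{On the Absence of Constant-Depth Quantum Advantage in Optimization on Tree-Like Graphs: A Long-Memory Message-Passing Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quantum approximate optimization algorithm (QAOA) is usually analyzed on sparse graphs with few short cycles. It has been open whether, at some constant depth, it outperforms every classical local algorithm on such graphs. This paper proves that it does not, for any degree, depth, and local objective. More generally, every finitely dependent process on a tree is a weak limit of outputs of classical local algorithms. The proof carries Takeuchi's long-memory strategy from estimation over to sampling. First, independent private samples of the target process are glued together in many small steps. Second, each step is communicated by messages that retain their entire past, so that convergence follows from the monotonicity of mutual information. Last, a rejection rule gives the messages on every edge exactly their intended law, which prevents errors from spreading. The radius of the classical algorithm is independent of the size of the graph, although no explicit bound on it is obtained.
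\end{abstract}

\begin{IEEEkeywords}
Quantum approximate optimization algorithm, local algorithms, finitely dependent processes, long memory, message-passing.
\end{IEEEkeywords}

\section{Introduction}
\subsection{Motivation}
\IEEEPARstart{C}{onsider} a sparse graph $G$ with $n$ vertices, a finite alphabet $\Sigma$, and the problem of finding an assignment $\sigma\in\Sigma^{V(G)}$ that makes
\begin{equation} \label{objective}
H(\sigma)=\sum_{v\in V(G)}f_{v}(\sigma_{B_{r}(v)})
\end{equation}
large. In (\ref{objective}), $B_{r}(v)$ is the ball of a fixed radius $r$ around $v$, and $f_{v}$ takes values in $[0,1]$. Maximum cut, maximum independent set, and maximum $k$-satisfiability can all be written in this form.

The quantum approximate optimization algorithm (QAOA)~\cite{Farhi14} applies $p$ layers of gates along the edges of $G$ and measures all qubits. Its natural competitors are classical \emph{local algorithms}, in which every vertex computes its symbol from a bounded neighborhood and from independent random labels placed there. For constant $p$, the expected value of $H$ under QAOA is easy to compute classically. That computation does not produce an assignment with this value. A basic question is thus whether QAOA, or any other local quantum algorithm, attains a value that no classical local algorithm can approach. The standard setting for the question is that of locally tree-like graphs, which include graphs of large girth and sparse random instances.

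For maximum cut, classical local algorithms that match or beat QAOA were found by Hastings~\cite{Hastings19} for $p=1$ and by Marwaha~\cite{Marwaha21} for $p=2$. See \cite{Barak22} for further comparisons. At larger depth the comparison turned in favor of QAOA. For large degrees, depth $11$ surpassed the unconditional classical guarantees known at the time~\cite{Basso22}. For cubic graphs of a given girth, QAOA improved the known lower bounds on the maximum cut~\cite{Farhi25}.

Limitations of QAOA have been derived from the overlap gap property~\cite{Farhi20,Chou21}. The closest result to this paper is due to Chen, Huang, and Marwaha~\cite{Chen23}, who built on \cite{Huang21,Jones22}. For random constraint satisfaction problems with even predicates, they showed that classical local algorithms match shallow quantum circuits asymptotically as the degree tends to infinity. Their argument passes through a mean-field spin glass and leaves a gap at each finite degree. To the best of our knowledge, no comparison valid for all depths was available at a fixed degree, even for maximum cut on random cubic graphs.

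The only feature of quantum circuits used below is \emph{finite dependence}: the outputs on sets that are far apart are independent. This abstraction is standard in distributed computing~\cite{Gavoille09,Akbari25}. A finitely dependent process need not be the exact output of a local algorithm, even on the line~\cite{Holroyd16}. On amenable graphs it can be approximated by cutting the graph into large finite pieces, and much more is true~\cite{Spinka20}. Cutting does not work on a regular tree of degree at least three, where the boundary of each finite set is comparable to its volume. See \cite{Lyons17} for the resulting questions on trees.

One may try instead to draw the symbols gradually from local approximations of their conditional laws, as in decimation~\cite{Montanari07} or in the diffusion of \cite{Nam22}. Two difficulties arise. Symbols drawn simultaneously at distant vertices may have to be correlated. Furthermore, each approximation error enters all later conditional laws and may be amplified. A general quantum circuit offers no contraction estimate against either effect.

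Takeuchi~\cite{Takeuchi22} avoided contraction estimates in a different problem, the convergence of orthogonal approximate message-passing. He considered long-memory (LM) message-passing (MP), in which all earlier messages are kept and processed in a Bayes-optimal way. The observations are then nested, so that the error is monotone and must converge. He called this \emph{convergence in principle}. This paper applies the idea to sampling. The signal is a fictitious run of the quantum algorithm, posterior sampling replaces the posterior mean, and the mutual information across an edge replaces the mean-square error.

\subsection{Contributions}
This paper makes three contributions.

The first is a simulation theorem (Theorem~\ref{THEOREM_TREE}). On any random tree, a classical local algorithm reproduces the local marginals of any finitely dependent process to any prescribed accuracy. For bounded degrees, the approximation is uniform over all graphs of large girth (Theorem~\ref{THEOREM_GRAPH}).

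The second is a negative answer to the question above. Local quantum algorithms and classical local algorithms have the same optimal value on every locally tree-like ensemble (Corollary~\ref{COROLLARY_VALUE}). On random regular graphs this extends to logarithmic depth (Corollary~\ref{COROLLARY_LOG}). For worst-case graphs of bounded degree and large girth, a linear-time classical algorithm comes within $\epsilon n$ of any constant-depth circuit (Corollary~\ref{COROLLARY_CIRCUIT}).

The third is a pair of tools for the two difficulties above. Lemma~\ref{LEMMA_DIAGONAL} shows that simultaneous innovations are almost independent at most levels of erasure. Lemma~\ref{LEMMA_CORRECTION} turns approximate MP on a tree into an algorithm in which the failure probability of a vertex is controlled by its own approximation error alone.

\subsection{Organization}
Section~\ref{sec2} collects two lemmas on nested observations. The classical algorithm is constructed in Section~\ref{sec3} and analyzed in Section~\ref{sec4}. Section~\ref{sec5} draws the consequences for optimization, and Section~\ref{sec6} lists what remains open. The longer proofs are in the appendices.

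\subsection{Notation}
A \emph{network} is a locally finite graph whose vertices and half-edges carry marks from a countable set. Marks encode constraints, signs, or gates. For a vertex set $A$, the subnetwork induced by the vertices within distance $r$ of $A$ is $B_{r}(A)$. The \emph{projection} of a vertex of a tree onto a subtree is the nearest vertex of that subtree.

The total variation distance is $\|P-Q\|=\sup_{F}|P(F)-Q(F)|$, and $\|P-Q\|_{A}$ is the distance between the marginals on $A$. We write $D(\cdot\|\cdot)$ for the Kullback--Leibler divergence, $I(\cdot;\cdot|\cdot)$ for conditional mutual information, and $\cA\vee\cB$ for the $\sigma$-field generated by $\cA$ and $\cB$. Logarithms are natural.

\section{Preliminaries} \label{sec2}
\subsection{Nested Observations}
This section involves no graphs. Two parties hold countably generated $\sigma$-fields $\cA$ and $\cB$ on a standard Borel probability space, with $I(\cA;\cB)<\infty$. We use two classical facts~\cite{Gray11}. Divergence and mutual information are continuous along increasing sequences of $\sigma$-fields. Moreover, conditional mutual information is the least average divergence of the joint conditional law from a product of conditional laws.

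For $\cA'\subset\cA$ and $\cB'\subset\cB$, the chain rule gives
\begin{align}
I(\cA;\cB|\cA'\vee\cB')={}&I(\cA;\cB)-I(\cA';\cB) \nonumber\\
&-I(\cA;\cB')+I(\cA';\cB'). \label{rectangle}
\end{align}
The next lemma is our form of convergence in principle.

\begin{lemma} \label{LEMMA_NESTED}
Let $\cA^{t}\uparrow\cA^{\infty}\subset\cA$ and $\cB^{t}\uparrow\cB^{\infty}\subset\cB$, where $t=0,1,\ldots$. Then
\begin{equation} \label{convergence}
\lim_{t\to\infty}I(\cA;\cB|\cA^{t}\vee\cB^{t})=I(\cA;\cB|\cA^{\infty}\vee\cB^{\infty}),
\end{equation}
\begin{equation} \label{telescope}
\sum_{t\geq1}I(\cA^{t};\cB|\cA^{t-1}\vee\cB^{t-1})\leq I(\cA;\cB|\cA^{0}\vee\cB^{0}).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Take $(\cA',\cB')=(\cA^{t},\cB^{t})$ in (\ref{rectangle}). Each term on the right is monotone, bounded, and continuous in the limit, which proves (\ref{convergence}). Since $\cB^{0}\subset\cB^{t-1}\subset\cB$, the chain rule bounds the $t$th term of (\ref{telescope}) by $I(\cA^{t};\cB|\cA^{t-1}\vee\cB^{0})$. These bounds add up to at most $I(\cA;\cB|\cA^{0}\vee\cB^{0})$.
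\end{IEEEproof}

\subsection{Simultaneous Innovations}
Suppose next that the parties learn gradually, through increasing families $(\cA_{s})_{s\in[0,1]}$ and $(\cB_{s})_{s\in[0,1]}$ with $\cA_{1}=\cA$ and $\cB_{1}=\cB$. Divide $[0,1]$ into $m$ equal intervals. The dependence between what the two parties learn during the $i$th interval is
\begin{equation} \label{cell}
J_{i}^{(m)}=I\bigl(\cA_{i/m};\cB_{i/m}\,\big|\,\cA_{(i-1)/m}\vee\cB_{(i-1)/m}\bigr).
\end{equation}
By (\ref{telescope}), a typical $J_{i}^{(m)}$ is $O(1/m)$. We will repeat a step of this size $m$ times and therefore need $o(1/m)$.

\begin{lemma} \label{LEMMA_DIAGONAL}
Suppose that the underlying law $P$ satisfies $P\leq M\Pi$ on $\cA\vee\cB$, for a constant $M$ and a probability law $\Pi$ under which $\cA$ and $\cB$ are independent. Then
\begin{equation} \label{diagonal}
\lim_{m\to\infty}\frac{1}{m}\sum_{i=1}^{m}\min\{1,mJ_{i}^{(m)}\}=0.
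\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{proof_diagonal}.
\end{IEEEproof}

The lemma does not say that $\sum_{i}J_{i}^{(m)}$ vanishes. At a decoding threshold, both parties may learn a macroscopic amount of correlated information at once. Our algorithm will stay at one typical value of $s$ and will never cross such a threshold. The idea of removing correlations by choosing a typical erasure level comes from the pinning lemma~\cite{Montanari08}.

\section{Long-Memory Message-Passing} \label{sec3}
\subsection{Outline}
Suppose that a target law $\mu_{T}$ on $\Sigma^{V(T)}$ is given for each marked tree $T$, with dependence range $\ell\geq1$. A vertex plays two roles below. It is a processor, and it is the index of a symbol. In the second role we call it a \emph{site}.

The construction has two modules and a correction. In module~A, each vertex begins with a private sample of $\mu_{T}$ on the whole tree. These samples are merged along more and more edges, and every merged sample has exactly the target law. Maintaining an exact sample by local resampling is also the principle of the gate-by-gate sampler in \cite{Bravyi22}.

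Module~B describes how the data of module~A would be spread by LM messages. The two modules are idealizations, used only to define probability laws. The algorithm that is actually run generates the messages of module~B from independent private randomness and applies the correction.

\subsection{Notation}
A \emph{local rule} $\Phi$ of radius $R$ places independent uniform labels in $[0,1]$ on the vertices of a network $G$. Its output at $v$ is a measurable, isomorphism-invariant function of the labeled ball $B_{R}(v)$ rooted at $v$. The law of the output is $\Phi_{G}$. Each label is split into as many independent labels as needed.

Give every vertex $v$ the labels $U_{v},\Lambda_{v}^{1},\Lambda_{v}^{2},\ldots$. The \emph{color} of $v$ is the least $c$ for which $\Lambda_{v}^{c}$ is the strict maximum of $\Lambda^{c}$ on $B_{2\ell}(v)$. It is finite almost surely. Vertices of the same color are more than $2\ell$ apart. Hence they have no common neighbor, and their \emph{blocks} $B_{\ell}(v)$ are disjoint. The tree together with these labels is the \emph{environment}. It is fixed in the rest of this section.

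The design parameters are deterministic. They are a number of phases $\chi$, integers $0\leq i_{c}<m_{c}$ for $c\leq\chi$, and times $1=t_{1}<\cdots<t_{K+1}$, where $K=1+\sum_{c\leq\chi}m_{c}$.

The \emph{bin} of a vertex $z$ of color $c\leq\chi$ is $\lceil m_{c}U_{z}\rceil$. Let $Z_{c,j}$ be the set of vertices of color $c$ in bin $j$. The blocks in the first $i_{c}$ bins are erased permanently, and the surviving sites are
\begin{equation} \label{survivors}
W_{0}=V(T),\quad W_{c}=W_{c-1}\setminus\bigcup_{j\leq i_{c}}B_{\ell}(Z_{c,j}).
\end{equation}

\subsection{Module A (Gluing)}
At each step some edges are \emph{glued}. A connected component of the graph of glued edges is a \emph{cluster}. Each cluster holds a \emph{view}, which assigns a symbol to every surviving site of $T$, including the sites outside the cluster.

In step~$1$, no edge is glued, and the views of the single vertices are independent samples of $\mu_{T}$. Steps $2,\ldots,K$ correspond to the pairs $(c,j)$ with $1\leq c\leq\chi$ and $1\leq j\leq m_{c}$, in lexicographic order. The steps with a given $c$ form phase $c$. In step $(c,j)$, all edges incident to $Z_{c,j}$ are glued, and each resulting cluster $C$ forms its view on $W_{c}$ as follows:
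\begin{enumerate}
\item For each site $x\in W_{c}\setminus B_{\ell}(Z_{c,j})$, copy the symbol of $x$ from the view of the previous cluster that contains the projection of $x$ onto $C$.
\item Draw the symbols on $W_{c}\cap B_{\ell}(Z_{c,j})$ from their conditional law under $\mu_{T}$ given the copied symbols. Fresh randomness is used for each cluster and step.
\end{enumerate}

Each view is divided among the vertices of its cluster. In phase $c$, the \emph{location} of a site $x$ is $z$ if $x$ belongs to the block of a vertex $z$ of color $c$. Otherwise, and in step~$1$, it is $x$ itself. The symbol of $x$ in the view of $C$ is \emph{owned} by the projection of this location onto $C$. Thus, each resampled block has a single owner in each cluster. Let $\xi_{v}^{k}$ be the collection of symbols that $v$ owns after step $k$.

An edge $e$ splits $T$ into two sides, called left and right. Let $\cA_{e,k}$ be generated by $\xi_{v}^{1},\ldots,\xi_{v}^{k}$ for all $v$ on the left. Define $\cB_{e,k}$ likewise on the right, and let both be trivial for $k=0$. The dependence created across $e$ in step $k$ is
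\begin{equation} \label{Delta}
\Delta_{e,k}=I(\cA_{e,k};\cB_{e,k}|\cA_{e,k-1}\vee\cB_{e,k-1}).
\end{equation}

\subsection{Module B (Communication)}
Fix a sequence $c_{1},c_{2},\ldots$ in which every color appears infinitely often. In round $t<t_{K+1}$, each vertex $u$ of color $c_{t}$ speaks. It first \emph{releases} the symbols of $\xi_{u}^{k}$ at the sites in $B_{t}(u)$, for all $k$ with $t_{k}\leq t$. It then sends to each neighbor all symbols released by $u$ so far, together with all messages received from its other neighbors.

These are extrinsic LM messages. Each takes finitely many values and determines all earlier messages in the same direction. In one round, a vertex receives at most one message, and a speaker receives none.

The \emph{transcript} of an edge $e$ is the sequence of messages exchanged on it. Its law is $Q_{e}$. The \emph{history} of a vertex $u$ consists of its released symbols and the transcripts of its edges. Its law is $Q_{u}$. The same letters denote the probabilities of initial segments, and $\tau y$ is the transcript $\tau$ followed by a message $y$.

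Define a second law $\tilde{Q}_{u}$ on histories sequentially. When $u$ speaks, it draws the newly released symbols from their posterior law under $Q_{u}$ given its history, and forms its messages as above. When a message arrives on an edge $e$ with transcript $\tau$, it is drawn from $Q_{e}(\cdot|\tau)$ regardless of the rest of the history. Conditional laws on null events are fixed arbitrarily. The approximation error of $u$ is
\begin{equation} \label{defect}
D_{u}=D(Q_{u}\|\tilde{Q}_{u}).
\end{equation}

\subsection{Correction} \label{sec_correction}
Let $\eta_{u}=\|Q_{u}-\tilde{Q}_{u}\|^{1/2}$. Consider a transcript $\tau$ of an edge $e$ that ends with a message from $u$. We call it \emph{forbidden} if
\begin{equation} \label{forbidden}
(1-\eta_{u})\tilde{Q}_{u}(\tau)>Q_{e}(\tau),
\end{equation}
where $\tilde{Q}_{u}(\tau)$ is the probability under $\tilde{Q}_{u}$ that the transcript of $e$ begins with $\tau$.

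The actual algorithm follows the schedule of module~B. The vertices use independent private randomness and obey three rules:
\begin{enumerate}
\item Before the first round, $u$ \emph{fails} with probability $\eta_{u}$. Failure is permanent.
\item A speaker that has not failed draws its symbols and forms its messages as under $\tilde{Q}_{u}$. If one of the messages would create a forbidden transcript, the speaker discards all of them and fails. Otherwise it sends them.
\item A speaker $u$ that has failed, in this round or earlier, treats its edges independently. On an edge $e$ with transcript $\tau$, it sends $y$ with probability proportional to
\begin{equation} \label{complement}
Q_{e}(\tau y)-A_{u,e}(\tau y).
\end{equation}
Here $A_{u,e}(\tau y)$ is the probability, in the actual algorithm, that the transcript after this round is $\tau y$ and $u$ has not failed.
\end{enumerate}
The quantity $A_{u,e}$ depends only on the earlier rounds and on the second rule, so the definition is not circular. A failed vertex supplies exactly the probability that is missing from $Q_{e}$. Consequently, each neighbor sees the same law as if nothing had gone wrong.

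Finally, each vertex $x$ outputs the symbol that its history records for the site $x$ in the final view of its own cluster. If $x$ is erased, or the schedule has not delivered that symbol, it outputs a default symbol.

\section{Theoretical Analysis} \label{sec4}
\subsection{Simulation on Trees}
We impose two assumptions on the target.

\begin{assumption} \label{assumption_invariant}
The family $(\mu_{T})$ is measurable in $T$, and every isomorphism from $T$ to $T'$ carries $\mu_{T}$ to $\mu_{T'}$.
\end{assumption}

Assumption~\ref{assumption_invariant} ensures that the construction needs no distinguished vertex. A family given only on some trees, such as the $d$-regular tree, is extended to the others by independent uniform symbols.

\begin{assumption} \label{assumption_dependent}
Under each $\mu_{T}$, the symbols on any two vertex sets at distance greater than $\ell$ are independent.
\end{assumption}

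Assumption~\ref{assumption_dependent} concerns unconditional laws only. Conditioning on some symbols may create correlations of unbounded range.

\begin{lemma}[Gluing] \label{LEMMA_GLUING}
Suppose that Assumption~\ref{assumption_dependent} holds, and fix the environment.
\begin{itemize}
\item After each step, the views of distinct clusters are independent, and each has the law $\mu_{T}$ restricted to the surviving sites.
\item For every edge $e$, we have $I(\cA_{e,K};\cB_{e,K})<\infty$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{proof_gluing}.
\end{IEEEproof}

Now let $(T,o)$ be an arbitrary random rooted marked tree, and fix $r\geq0$. Write $\cN=B_{r+\ell}(o)$, and let $\cE$ be the finite set of edges incident to $\cN$. In the next lemma, the probability and expectation are over the environment.

\begin{lemma}[Choice of Parameters] \label{LEMMA_PARAMETERS}
Suppose that Assumptions~\ref{assumption_invariant} and \ref{assumption_dependent} hold. Fix $\chi$ and $\theta,\gamma\in(0,1)$.
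\begin{itemize}
\item There are $m_{c}$ and $i_{c}\leq\theta m_{c}$, for $c\leq\chi$, such that
\begin{equation} \label{Delta_small}
\E\min\Bigl\{1,\sum_{e\in\cE}\sum_{k=1}^{K}\Delta_{e,k}\Bigr\}\leq\gamma.
\end{equation}
\item Given these, there are $t_{2}<\cdots<t_{K}$ such that, with probability at least $1-\gamma$, for every $t_{K+1}$,
\begin{equation} \label{defect_small}
\sum_{u\in\cN}D_{u}\leq2\sum_{e\in\cE}\sum_{k=1}^{K}\Delta_{e,k}+\gamma.
\end{equation}
\end{itemize}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{proof_parameters}.
\end{IEEEproof}

\begin{lemma}[No Error Propagation] \label{LEMMA_CORRECTION}
Fix the environment. The algorithm of Section~\ref{sec_correction} is well defined and has the following properties:
\begin{itemize}
\item The transcript of every edge $e$ has exactly the law $Q_{e}$.
\item The probability that $u$ never fails and has history $h$ is at most $\tilde{Q}_{u}(h)$.
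\item The vertex $u$ fails with probability at most $(1+\deg u)\eta_{u}$, and $\eta_{u}\leq D_{u}^{1/4}$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{proof_correction}.
\end{IEEEproof}

The last bound involves neither the number of rounds nor the errors of other vertices. For this reason, no stability estimate for the messages is needed. The three lemmas yield the main theorem.

\begin{theorem}[Simulation on Trees] \label{THEOREM_TREE}
Suppose that Assumptions~\ref{assumption_invariant} and \ref{assumption_dependent} hold. For every random rooted marked tree $(T,o)$, every $r$, and every $\epsilon>0$, there is a local rule $\Phi$ such that
\begin{equation} \label{main}
\E\|\Phi_{T}-\mu_{T}\|_{B_{r}(o)}\leq\epsilon.
\end{equation}
The rule can be taken to be a finite lookup table that reads finitely many bits of each label.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{proof_tree}.
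\end{IEEEproof}

Outputs of local rules, also called block factors, are themselves finitely dependent. On a regular tree, the invariant finitely dependent processes and the block factors therefore have the same weak closure.

\subsection{Simulation on Finite Graphs}
Consider a class of finite networks that is closed under isomorphisms and induced subnetworks. A \emph{$p$-local sampler} assigns a law $\mu_{G}$ on $\Sigma^{V(G)}$ to each $G$ in the class, respects isomorphisms, and has two properties:
\begin{itemize}
\item For every vertex set $A$, the laws $\mu_{G}$ and $\mu_{B_{p}(A)}$ have the same marginal on $A$.
\item Sets at distance greater than $2p$ have independent symbols.
\end{itemize}

QAOA of depth $p$ on a graph is a $p$-local sampler. Indeed, conjugating an observable on $A$ by the circuit gives an observable that is supported on, and determined by, $B_{p}(A)$, and the initial state is a product state. For constraints of higher arity, the same holds on the factor graph with $2p$ in place of $p$. The argument also covers all constant-round distributed quantum algorithms with independent initial states.

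By Kolmogorov's extension theorem, a sampler defines $\mu_{T}$ on every tree whose finite induced subnetworks belong to the class. This family satisfies Assumptions~\ref{assumption_invariant} and \ref{assumption_dependent} with $\ell=\max\{1,2p\}$.

\begin{theorem}[Uniform Simulation] \label{THEOREM_GRAPH}
Consider a $p$-local sampler on networks of maximum degree $d$ with marks from a finite set. For every $r$ and $\epsilon>0$, there are an integer $R$, finitely many lookup-table rules $\Phi^{1},\ldots,\Phi^{N}$, and a probability vector $(\lambda_{i})$ such that
\begin{equation} \label{uniform}
\sum_{i=1}^{N}\lambda_{i}\|\Phi_{G}^{i}-\mu_{G}\|_{B_{r}(o)}\leq\epsilon
\end{equation}
for every network $G$ in the class and every vertex $o$ for which $B_{R}(o)$ is a tree.
\end{theorem}
\begin{IEEEproof}
The rooted trees on which $\mu_{T}$ is defined, finite or infinite, form a compact space $\mathcal{X}$ in the local topology. For a lookup-table rule $\Phi$, the function $F_{\Phi}(T,o)=\|\Phi_{T}-\mu_{T}\|_{B_{r}(o)}$ depends on a bounded ball, and hence is continuous on $\mathcal{X}$.

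Suppose that the convex hull of these functions is disjoint from the open convex set $\{F\in C(\mathcal{X}):\max F<\epsilon\}$. By the Hahn--Banach theorem, a nonzero signed measure separates the two sets. It is nonnegative, since the second set is closed under subtracting nonnegative functions. After normalization, it is a probability law under which $\E F_{\Phi}\geq\epsilon$ for all $\Phi$. This contradicts Theorem~\ref{THEOREM_TREE}.

Thus, some finite convex combination satisfies (\ref{uniform}) on all of $\mathcal{X}$. Let $R-r$ be at least $p$ and at least the radii of its rules. If $B_{R}(o)$ is a tree, the left-hand side of (\ref{uniform}) is the same for $G$ as for that tree.
\end{IEEEproof}

\begin{remark}
The error $\epsilon$ cannot be removed, because finitely dependent proper colorings of the line are not block factors~\cite{Holroyd16}. The ball $B_{r}(o)$ cannot be replaced by the whole graph, because local quantum algorithms on long cycles have global correlations that no classical local algorithm reproduces~\cite{LeGall19}. Theorem~\ref{THEOREM_GRAPH} shows that such correlations are of no help for the objective~(\ref{objective}).
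\end{remark}

\section{Optimization} \label{sec5}
\subsection{Random Instances}
In this subsection, $f_{v}$ is one fixed isomorphism-invariant function of the rooted ball $B_{r}(v)$ and its symbols. Let $G_{n}$ be random networks on $n$ vertices that are \emph{locally tree-like}: for each radius, the ball around a uniformly chosen vertex converges in distribution to the corresponding ball in a random rooted tree $(T,o)$. Examples are random regular graphs, regular graphs of diverging girth, Erd\H{o}s--R\'enyi graphs of constant average degree, and the factor graphs of random $k$-SAT and $k$-XORSAT at any constant density.

For a local sampler $\mu$, define
\begin{equation}
\mathrm{val}(\mu)=\lim_{n\to\infty}\frac{1}{n}\E\,\E_{\mu_{G_{n}}}[H]=\E\,\E_{\mu_{T}}[f_{o}].
\end{equation}
The limit exists because $\E_{\mu_{G}}[f_{v}]$ is a bounded function of a ball of fixed radius.

\begin{corollary}[Constant Depth] \label{COROLLARY_VALUE}
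For every locally tree-like ensemble and every such objective,
\begin{equation} \label{values}
\sup_{\text{local samplers }\mu}\mathrm{val}(\mu)=\sup_{\text{local rules }\Phi}\mathrm{val}(\Phi).
\end{equation}
In particular, for each $\epsilon>0$, a single classical local rule has value at least that of QAOA minus $\epsilon$, for all constant depths and all angles.
\end{corollary}
\begin{IEEEproof}
Every local rule is a local sampler. Conversely, (\ref{main}) implies $|\mathrm{val}(\Phi)-\mathrm{val}(\mu)|\leq\epsilon$. For the last claim, choose a rule within $\epsilon$ of the supremum.
\end{IEEEproof}

The identity (\ref{values}) can be used in both directions. The QAOA values computed in \cite{Basso22,Farhi25} become lower bounds for classical local algorithms. Every upper bound for classical local algorithms, such as that of \cite{Rahman17} for independent sets, holds for local quantum algorithms with the same constant.

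\begin{corollary}[Logarithmic Depth] \label{COROLLARY_LOG}
Let $G_{n}$ be a uniformly random $d$-regular graph with $d\geq3$, and let $\epsilon>0$ and $a<1/2$. There is a local rule whose output $\sigma$ satisfies, with probability tending to one,
\begin{equation}
H(\sigma)\geq\E_{\mu_{G_{n}}}[H]-\epsilon n
\end{equation}
simultaneously for all $p$-local samplers $\mu$ with $p\leq a\log_{d-1}n$.
\end{corollary}
\begin{IEEEproof}
Let $v^{*}$ be the common value in (\ref{values}), and put $p_{n}=\lfloor a\log_{d-1}n\rfloor$. The ball $B_{p_{n}+r}(v)$ contains a cycle with probability $O((d-1)^{2p_{n}}/n)=o(1)$. When it contains none, $\E_{\mu_{G_{n}}}[f_{v}]=\mathrm{val}(\mu)\leq v^{*}$ for all the samplers in question. With high probability, they therefore all satisfy $\E_{\mu_{G_{n}}}[H]\leq(v^{*}+o(1))n$.

Choose $\Phi$ with $\mathrm{val}(\Phi)>v^{*}-\epsilon/2$. Changing one label changes $H(\sigma)$ by a bounded amount, so $H(\sigma)/n\to\mathrm{val}(\Phi)$ in probability.
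\end{IEEEproof}

Since the bound is simultaneous, the angles of QAOA may be optimized after the instance has been seen.

\subsection{Worst-Case Instances}
We finally allow arbitrary functions $f_{v}$ in (\ref{objective}) and arbitrary gates. A \emph{depth-$p$ circuit on $G$} has one qubit per vertex and starts from a product state. It applies $p$ layers of gates on disjoint edges and vertices of $G$, and then measures every qubit. Reading a gate to constant precision and evaluating one $f_{v}$ count as unit operations.

\begin{corollary}[Arbitrary Shallow Circuits] \label{COROLLARY_CIRCUIT}
For all $d$, $p$, $r$, and $\epsilon>0$, there are an integer $g$ and a randomized classical algorithm with running time $O(n)$ and the following property. Its input is a graph $G$ of maximum degree $d$ and girth at least $g$, a depth-$p$ circuit on $G$ with output law $\mu$, and an objective~(\ref{objective}). Its output satisfies $H(\sigma)\geq\E_{\mu}[H]-\epsilon n$ with probability $1-e^{-\Omega(n)}$.
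\end{corollary}
\begin{IEEEproof}
The marginal on $B_{r}(v)$ depends on a bounded number of gates and initial states. Rounding all of them to a sufficiently fine finite net changes each such marginal by at most $\epsilon/3$. Record the rounded circuit as marks on $G$. Executing the recorded circuit is a $p$-local sampler with finitely many marks.

Apply Theorem~\ref{THEOREM_GRAPH} with accuracy $\epsilon/3$, and let $g=2R+2$. Summing (\ref{uniform}) over the vertices shows that one of the $N$ rules has expected objective at least $\E_{\mu}[H]-2\epsilon n/3$. Run all the rules and keep the best output. The probability bound follows from the bounded-differences inequality.
\end{IEEEproof}

\section{Conclusions} \label{sec6}
This paper has shown that classical local algorithms reproduce the local statistics of every finitely dependent process on a tree to arbitrary accuracy. As a result, constant-depth QAOA has no advantage in solution quality over classical local algorithms on locally tree-like graphs, at any fixed degree. The LM strategy supplies convergence for a target about which nothing is assumed beyond finite dependence, and the correction removes the need for stability.

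Several questions are not answered. First, the proof gives no explicit bound on the classical radius, which may be far larger than $p$. An advantage of QAOA at equal depth, or at the minimal girth $2p+2$ considered in \cite{Farhi25}, is therefore not excluded. Second, the correction relies on the independence of the branches of a tree, so graphs with many short cycles require a different argument. Last, Theorem~\ref{THEOREM_TREE} gives weak approximation. It does not decide whether every invariant finitely dependent process on a regular tree is exactly a factor of independent labels.

\appendices
\section{Proofs}
\subsection{Proof of Lemma~\ref{LEMMA_DIAGONAL}} \label{proof_diagonal}
Let $\rho=dP/d\Pi\leq M$, and fix $\gamma>0$. There are finite-valued variables $a$ and $b$, measurable with respect to $\cA$ and $\cB$, and a strictly positive function $g=g(a,b)$ such that
\begin{equation}
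\E_{\Pi}[g]=1,\quad D(P\|g\Pi)\leq\gamma.
\end{equation}
Indeed, the divergence of $P$ from $\E_{\Pi}[\rho|a,b]\Pi$ equals $D(P\|\Pi)$ minus the divergence between the two laws of $(a,b)$. It tends to zero as $a$ and $b$ are refined. Mixing $\E_{\Pi}[\rho|a,b]$ with a small multiple of the constant $1$ makes it positive at an arbitrarily small cost. Below, $C$ denotes constants that depend only on $g$ and $M$.

Fix $m$ and put $\cF_{i}=\cA_{i/m}\vee\cB_{i/m}$. Let $\boldsymbol{p}_{i}$ be the vector of conditional probabilities of $a$ given $\cA_{i/m}$ under $\Pi$. Define $\boldsymbol{q}_{i}$ in the same way from $b$ and $\cB_{i/m}$. With $\boldsymbol{G}$ the matrix of values of $g$, independence gives
\begin{equation}
g_{i,j}:=\E_{\Pi}[g|\cA_{i/m}\vee\cB_{j/m}]=\boldsymbol{p}_{i}^{\mathrm{T}}\boldsymbol{G}\boldsymbol{q}_{j}.
\end{equation}
These variables lie between the minimum and maximum of $g$. Let $\rho_{i}=\E_{\Pi}[\rho|\cF_{i}]$, and define
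\begin{equation}
\phi_{i}=\frac{\rho_{i}}{\rho_{i-1}},\quad
\phi_{i}'=\frac{g_{i,i}}{g_{i-1,i-1}},\quad
\pi_{i}=\frac{g_{i,i-1}\,g_{i-1,i}}{g_{i-1,i-1}^{2}}.
\end{equation}
Each is a conditional density on $\cF_{i}$ given $\cF_{i-1}$ with respect to $\Pi$. The first belongs to $P$, the second to $g\Pi$, and the third is a product density.

Put $\kappa_{i}=\E_{P}\log(\phi_{i}/\phi_{i}')$ and $\psi_{i}=\phi_{i}'/\pi_{i}$. The chain rule for divergence gives $\kappa_{i}\geq0$ and $\sum_{i}\kappa_{i}\leq\gamma$. Since $\pi_{i}$ is a product density and $\log x\leq x-1$,
\begin{align}
J_{i}^{(m)}&\leq\E_{P}\log\frac{\phi_{i}}{\pi_{i}}
=2\kappa_{i}+\E_{P}\log\frac{\pi_{i}\psi_{i}^{2}}{\phi_{i}} \nonumber\\
&\leq2\kappa_{i}+\E_{\Pi}[\rho_{i-1}\pi_{i}\psi_{i}^{2}]-1 \nonumber\\
&=2\kappa_{i}+\E_{\Pi}[\rho_{i-1}\pi_{i}(\psi_{i}-1)^{2}]. \label{cell_bound}
\end{align}
The last line uses $\E_{\Pi}[\rho_{i-1}\pi_{i}]=\E_{\Pi}[\rho_{i-1}\pi_{i}\psi_{i}]=1$.

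Write $\boldsymbol{x}_{i}=\boldsymbol{p}_{i}-\boldsymbol{p}_{i-1}$ and $\boldsymbol{y}_{i}=\boldsymbol{q}_{i}-\boldsymbol{q}_{i-1}$. Expanding the bilinear forms yields
\begin{equation}
\psi_{i}-1=\frac{g_{i-1,i-1}\boldsymbol{x}_{i}^{\mathrm{T}}\boldsymbol{G}\boldsymbol{y}_{i}
-(\boldsymbol{x}_{i}^{\mathrm{T}}\boldsymbol{G}\boldsymbol{q}_{i-1})(\boldsymbol{p}_{i-1}^{\mathrm{T}}\boldsymbol{G}\boldsymbol{y}_{i})}{g_{i,i-1}\,g_{i-1,i}}.
\end{equation}
Hence $|\psi_{i}-1|\leq C|\boldsymbol{x}_{i}||\boldsymbol{y}_{i}|$, where $|\cdot|$ is the Euclidean norm.

Let $\alpha_{i}=\E_{\Pi}|\boldsymbol{x}_{i}|^{2}$ and $\beta_{i}=\E_{\Pi}|\boldsymbol{y}_{i}|^{2}$. Martingale increments are orthogonal, so $\sum_{i}\alpha_{i}\leq1$ and $\sum_{i}\beta_{i}\leq1$. The vectors $\boldsymbol{x}_{i}$ and $\boldsymbol{y}_{i}$ are independent under $\Pi$, and $\rho_{i-1}\pi_{i}\leq C$. Thus, (\ref{cell_bound}) gives $J_{i}^{(m)}\leq2\kappa_{i}+C\alpha_{i}\beta_{i}$. Using $\min\{1,x\}\leq\sqrt{x}$ and the Cauchy--Schwarz inequality, we obtain
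\begin{align}
\frac{1}{m}\sum_{i}\min\{1,mJ_{i}^{(m)}\}
&\leq2\gamma+\sqrt{\frac{C}{m}}\sum_{i}\sqrt{\alpha_{i}\beta_{i}} \nonumber\\
&\leq2\gamma+\sqrt{C/m}.
\end{align}
Letting $m\to\infty$ and then $\gamma\to0$ proves (\ref{diagonal}).

\subsection{Proof of Lemma~\ref{LEMMA_GLUING}} \label{proof_gluing}
We prove the first property by induction. It holds in step~$1$. Consider a cluster $C$ in step $(c,j)$, and partition its copied sites according to the previous cluster from which they are copied.

If $x$ and $y$ belong to different parts, their projections onto $C$ lie in different previous clusters. The path from $x$ to $y$ contains the path between these projections. It therefore contains a newly glued edge, and hence a vertex of $Z_{c,j}$. Neither $x$ nor $y$ lies in the block of that vertex, so their distance exceeds $2\ell$.

Applying Assumption~\ref{assumption_dependent} to one part and the union of the others shows that the parts are mutually independent under $\mu_{T}$. By the induction hypothesis, the copied parts are also independent and have the marginals of $\mu_{T}$. Thus, the copied symbols have the correct joint law, and conditional sampling extends it to $W_{c}$. Distinct clusters use disjoint families of previous views and independent randomness. This proves the first property.

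For the second property, let $S$ be the set of sites within distance $\ell$ of an endpoint of $e$, and put $M=|\Sigma|^{|S|}$. A site outside $S$ is always located on its own side of $e$. The two sides with $S$ removed are independent under $\mu_{T}$. Writing $\mu^{\mathrm{L}}$ and $\mu^{\mathrm{R}}$ for their laws, we have
\begin{equation} \label{domination}
\mu_{T}\leq M\,\mu^{\mathrm{L}}\otimes\mu^{\mathrm{R}}\otimes\mathrm{Unif}(\Sigma^{S}).
\end{equation}
Under the product law on the right, the sites located on the left are independent of those located on the right, in every phase.

If $e$ is not glued by step $k$, then $\cA_{e,k}$ and $\cB_{e,k}$ are independent. Otherwise, let $C$ be the cluster containing $e$, and let $(\sigma_{\mathrm{L}},\sigma_{\mathrm{R}})$ be its view, divided according to location. This is also its division according to owner. Let $(Y_{\mathrm{L}},Y_{\mathrm{R}})$ be the copied part of the view. Every other cluster lies on one side of $e$ and forms its view from the data on that side and fresh randomness. Such clusters do not affect the mutual information across $e$.

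Consider a copied site $x\notin S$ on the left. It is copied from a previous cluster that contains a left vertex, and its previous location is on the left. Its previous owner lies on the path between these two vertices, and so is on the left as well. The same holds on the right. Now adjoin the copied symbols in $S$ to both $\cA_{e,k-1}$ and $\cB_{e,k-1}$, and call the results $\cA^{+}$ and $\cB^{+}$. They determine $Y_{\mathrm{L}}$ and $Y_{\mathrm{R}}$, respectively, and their mutual information exceeds $I(\cA_{e,k-1};\cB_{e,k-1})$ by at most $2\log M$.

Compare the true law with the product law in which $\cA^{+}$ and $\cB^{+}$ are independent, $\sigma_{\mathrm{L}}$ is drawn given $Y_{\mathrm{L}}$, and $\sigma_{\mathrm{R}}$ is drawn given $Y_{\mathrm{R}}$. The chain rule gives
\begin{align}
I(\cA_{e,k};\cB_{e,k})
&\leq I(\cA^{+};\cB^{+})+I(\sigma_{\mathrm{L}};\sigma_{\mathrm{R}})-I(Y_{\mathrm{L}};Y_{\mathrm{R}}) \nonumber\\
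&\leq I(\cA_{e,k-1};\cB_{e,k-1})+3\log M,
\end{align}
where (\ref{domination}) gives $I(\sigma_{\mathrm{L}};\sigma_{\mathrm{R}})\leq\log M$. Induction on $k$ completes the proof.

\subsection{Proof of Lemma~\ref{LEMMA_PARAMETERS}} \label{proof_parameters}
We choose $(m_{c},i_{c})$ for $c=1,\ldots,\chi$ in turn. Later choices do not affect earlier steps, and $\Delta_{e,1}=0$.

Suppose that phases $1,\ldots,c-1$ are fixed, and consider a candidate $(m_{c},i_{c})=(m,i)$. Let $k$ be the step $(c,j)$. If $j\leq i$, nothing is resampled and $\Delta_{e,k}=0$. We also have $\Delta_{e,k}=0$ if $e$ is not glued by step $k$. Otherwise, only the cluster containing $e$ contributes to (\ref{Delta}), since the new views are conditionally independent given the past. By Lemma~\ref{LEMMA_GLUING}, for $j>i$ we have in all cases
\begin{equation} \label{Delta_formula}
\Delta_{e,k}\leq I\bigl(\sigma_{X_{j}};\sigma_{X_{j}'}\,\big|\,\sigma_{W_{c}\setminus(X_{j}\cup X_{j}')}\bigr),\quad\sigma\sim\mu_{T}.
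\end{equation}
Here $X_{j}$ and $X_{j}'$ are the sites of $W_{c}\cap B_{\ell}(Z_{c,j})$ located on the left and right of $e$.

Condition on the entire environment except the labels $U_{z}$ of the vertices of color $c$. This fixes $W_{c-1}$. Let $\cA_{s}$ be generated by those labels on the left, and by the symbols at the sites of $W_{c-1}$ located on the left, omitting the blocks of color $c$ with $U_{z}\leq1-s$. Define $\cB_{s}$ likewise on the right. The labels are mutually independent and independent of $\sigma$. Hence (\ref{domination}) verifies the hypothesis of Lemma~\ref{LEMMA_DIAGONAL}. Write $J_{e,1}^{(m)},\ldots,J_{e,m}^{(m)}$ for the resulting quantities (\ref{cell}).

For $j=i+1$, the right-hand side of (\ref{Delta_formula}), averaged over these labels, is exactly $J_{e,m-i}^{(m)}$. Exchanging bins $i+1$ and $j$ preserves the law of the labels, so the average is the same for every $j>i$. By Jensen's inequality,
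\begin{align}
&\E\min\Bigl\{1,\sum_{e\in\cE}\sum_{k\text{ in phase }c}\Delta_{e,k}\Bigr\} \nonumber\\
&\qquad\leq\E\min\Bigl\{1,m\sum_{e\in\cE}J_{e,m-i}^{(m)}\Bigr\}. \label{phase_bound}
\end{align}
The set $\cE$ is finite. Lemma~\ref{LEMMA_DIAGONAL} and dominated convergence therefore show that the average of the right-hand side over $0\leq i<m$ tends to zero as $m\to\infty$. At least a fraction $\theta$ of these indices satisfy $i\leq\theta m$. For large $m$, one of them makes (\ref{phase_bound}) at most $\gamma/\chi$. Summing over the phases proves (\ref{Delta_small}).

We turn to the second property. The laws $Q_{u}$ and $\tilde{Q}_{u}$ differ only in the conditional laws of incoming messages. The chain rule gives
\begin{equation} \label{defect_chain}
D_{u}=\sum_{e\ni u}\sum_{t}I(y_{e}^{t};h_{u}^{t-1}|\tau_{e}^{t-1}).
\end{equation}
The inner sum is over the rounds in which $u$ receives a message $y_{e}^{t}$ on $e$, and $h_{u}^{t-1}$ and $\tau_{e}^{t-1}$ are the history and transcript before that round.

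Suppose that $u$ is on the right of $e$. Let $\cA^{t}$ and $\cB^{t}$ be generated by the messages sent across $e$ up to round $t$ from the left and from the right. Then $\tau_{e}^{t}$ generates $\cA^{t}\vee\cB^{t}$. Let $t_{k}\leq t<t_{k+1}$. Because the messages are extrinsic, we have $\cA^{t}\subset\cA_{e,k}$ and $\cB^{t}\subset\cB_{e,k}$, and $h_{u}^{t-1}$ is measurable with respect to $\cA^{t-1}\vee\cB_{e,k}$. The $t$th term in (\ref{defect_chain}) is thus at most $I(\cA^{t};\cB_{e,k}|\cA^{t-1}\vee\cB^{t-1})$. By (\ref{telescope}), these rounds together contribute at most
\begin{equation} \label{stage_bound}
I(\cA_{e,k};\cB_{e,k}|\cA^{t_{k}-1}\vee\cB^{t_{k}-1}),
\end{equation}
whatever the values of $t_{k+1},\ldots,t_{K+1}$.

For $k=1$, (\ref{stage_bound}) is zero. For $k\geq2$, fix $t_{1},\ldots,t_{k-1}$ and let $t_{k}\to\infty$. Every symbol of the first $k-1$ steps is eventually released and forwarded to $e$, and no message forgets anything. Hence $\cA^{t_{k}-1}\uparrow\cA_{e,k-1}$ and $\cB^{t_{k}-1}\uparrow\cB_{e,k-1}$. By Lemma~\ref{LEMMA_GLUING} and (\ref{convergence}), the quantity (\ref{stage_bound}) converges to $\Delta_{e,k}$ in every environment.

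We may therefore choose $t_{2},\ldots,t_{K}$ in turn so that, for each $k$, the sum of (\ref{stage_bound}) over $e\in\cE$ exceeds $\sum_{e\in\cE}\Delta_{e,k}+\gamma/(2K)$ with probability at most $\gamma/K$. Each edge is counted for at most two vertices $u$, which gives (\ref{defect_small}).

\subsection{Proof of Lemma~\ref{LEMMA_CORRECTION}} \label{proof_correction}
Suppose inductively that the algorithm is well defined before round $t$, and that every transcript up to that time has its law under $Q_{e}$.

We use the rectangle property of communication protocols~\cite{Kushilevitz97}. Fix an edge $e\ni u$. A transcript $\tau$ occurs if and only if each side of $e$, when fed the messages of the other side in $\tau$, produces its own messages in $\tau$. These two events depend on disjoint sets of private randomness. Thus, $Q_{e}(\tau)=a_{e}(\tau)b_{e}(\tau)$, where $a_{e}$ is the probability for the side of $u$ and $b_{e}$ that for the far side. Appending a message from $u$ does not change $b_{e}$. Appending a message $y$ from the far side does not change $a_{e}$, so that
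\begin{equation}
b_{e}(\tau y)/b_{e}(\tau)=Q_{e}(y|\tau)\quad\text{if }Q_{e}(\tau)>0.
\end{equation}

The far sides of the edges at $u$ are disjoint. The joint probability of a history and a failure status of $u$ is therefore $\prod_{e\ni u}b_{e}(\tau_{e})$ times a factor arising from the choices of $u$ itself. It follows that each message received by $u$ before round $t$ has the law $Q_{e}(\cdot|\tau_{e})$, conditionally on the history and status of $u$. This is the rule that defines $\tilde{Q}_{u}$.

Consequently, the probability that $u$ has history $h$ after round $t$ and has not failed is
\begin{equation} \label{alive}
(1-\eta_{u})\tilde{Q}_{u}(h)
\end{equation}
if $u$ creates no forbidden transcript in $h$, and zero otherwise. If $u$ speaks in round $t$, then (\ref{forbidden}) and (\ref{alive}) imply $A_{u,e}(\tau y)\leq Q_{e}(\tau y)$. The weights (\ref{complement}) are thus nonnegative.

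Their sum over $y$ is $Q_{e}(\tau)-\sum_{y}A_{u,e}(\tau y)$. By the induction hypothesis, this is the probability that the previous transcript is $\tau$ and that $u$ uses the third rule. The third rule therefore contributes exactly (\ref{complement}) to the probability of $\tau y$, and the total is $Q_{e}(\tau y)$. This completes the induction and proves the first two properties.

For the last property, let $F_{e}$ be the event that the transcript of $e$ has a forbidden initial segment ending with a message from $u$. Summing (\ref{forbidden}) over the minimal such segments gives $(1-\eta_{u})\tilde{Q}_{u}(F_{e})\geq Q_{u}(F_{e})$. Hence
\begin{equation}
\eta_{u}\tilde{Q}_{u}(F_{e})\leq\tilde{Q}_{u}(F_{e})-Q_{u}(F_{e})\leq\eta_{u}^{2}.
\end{equation}
Thus $\tilde{Q}_{u}(F_{e})\leq\eta_{u}$. This also holds if $\eta_{u}=0$, in which case nothing is forbidden. By (\ref{alive}), the failure probability is at most $\eta_{u}+\sum_{e\ni u}\tilde{Q}_{u}(F_{e})\leq(1+\deg u)\eta_{u}$. Pinsker's inequality gives $\eta_{u}\leq D_{u}^{1/4}$.

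\section{Proof of Theorem~\ref{THEOREM_TREE}} \label{proof_tree}
It suffices to prove (\ref{main}) with $9\epsilon$ in place of $\epsilon$, for $\epsilon<1$. Since $\cN$ is finite, we can choose $b$, $\chi$, and $\theta$ so that each of the following events has probability at least $1-\epsilon$:
\begin{enumerate}
\item $\sum_{u\in\cN}(2+\deg u)\leq b$.
\item All vertices of $B_{r}(o)$ have color at most $\chi$.
\item $U_{z}>\theta$ for all $z\in\cN$.
\end{enumerate}
Take $0<\gamma\leq\epsilon^{2}$ with $b(3\sqrt{\gamma})^{1/4}\leq\epsilon$, and apply Lemma~\ref{LEMMA_PARAMETERS}. By Markov's inequality, with probability at least $1-2\epsilon$ we have
\begin{equation} \label{good_defect}
\sum_{u\in\cN}D_{u}\leq2\sqrt{\gamma}+\gamma\leq3\sqrt{\gamma}.
\end{equation}

On the second event, $B_{r}(o)$ lies in a single final cluster. On the third, none of its sites is erased. In the final view of that cluster, the owner of a site $x\in B_{r}(o)$ lies on the path from $x$ to its location, and hence in $\cN$. Choose $t_{K+1}$ so large that, outside an event of probability $\epsilon$, the schedule delivers each of these symbols from its owner to both $x$ and $o$. The delivery paths lie in $\cN$.

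Fix an environment in which all these conditions and (\ref{good_defect}) hold. The excluded environments have probability at most $6\epsilon$. Let $Y$ be the collection of these symbols as recorded in the history of $o$. By Lemma~\ref{LEMMA_GLUING}, its law under $Q_{o}$ is the marginal of $\mu_{T}$ on $B_{r}(o)$.

Let $X$ be the output of the actual algorithm on $B_{r}(o)$. Vertices that have not failed forward symbols unchanged. Hence $X=Y$ unless some vertex of $\cN$ fails. For every set $F$ of configurations, Lemma~\ref{LEMMA_CORRECTION} gives
\begin{align}
\Pr(X\in F)&\leq\tilde{Q}_{o}(Y\in F)+\sum_{u\in\cN}(1+\deg u)\eta_{u} \nonumber\\
&\leq\mu_{T}(F)+\sum_{u\in\cN}(2+\deg u)D_{u}^{1/4} \nonumber\\
&\leq\mu_{T}(F)+\epsilon.
\end{align}
We now average over the labels in the environment. By convexity, the law of $X$ given $(T,o)$ is at expected distance at most $7\epsilon$ from the marginal of $\mu_{T}$.

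It remains to make the algorithm local, since $Q_{u}$ and $Q_{e}$ may depend on the infinite environment. Once the deterministic parameters are fixed, the construction makes no reference to $o$ and respects isomorphisms. It is measurable in the environment, because the conditional laws in module~A are almost sure limits of conditional laws given finitely many sites. Further independent labels supply the private randomness and order the finite sets from which the vertices sample. The output at each vertex $x$ is therefore one fixed measurable function $\Psi$ of the labeled tree rooted at $x$.

Let $\nu$ be the law of the labeled tree rooted at a uniformly chosen vertex of $B_{r}(o)$. The $\sigma$-field of labeled rooted trees is generated by an increasing sequence of finite partitions, each determined by a bounded ball and finitely many bits of its labels. By martingale convergence, some lookup-table rule $\Phi$ satisfies $\nu(\Phi\neq\Psi)\leq\epsilon/b$. On balls that contain a cycle, let $\Phi$ output a default symbol.

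The probability that $\Phi$ and $\Psi$ disagree somewhere on $B_{r}(o)$ is at most
\begin{equation}
\Pr(|B_{r}(o)|>b)+b\,\nu(\Phi\neq\Psi)\leq2\epsilon.
\end{equation}
Thus, $\E\|\Phi_{T}-\mu_{T}\|_{B_{r}(o)}\leq9\epsilon$, which proves Theorem~\ref{THEOREM_TREE}.

\end{document}
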